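\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newcommand\bR{\mathbb{R}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\bE{\mathbb{E}}
\newcommand\bP{\mathbb{P}}
\newcommand\cF{\mathcal{F}}
\newcommand\cG{\mathcal{G}}
\newcommand\cD{\mathcal{D}}
\newcommand\cA{\mathcal{A}}
\newcommand\ep{\varepsilon}

\begin{document}

\title[Generic unique ergodicity on the line]{Generic unique ergodicity for the stochastic reaction-diffusion equation on the line with super-linear multiplicative noise and strong dissipativity}
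\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the long time behavior of the stochastic reaction-diffusion equation
$$
\partial_tu=u_{xx}+g(u)+h+\sigma(u)\dot F,\qquad (t,x)\in\bR_+\times\bR,
$$
where $\dot F$ is space-time white noise or a colored noise of finite range. The reaction term $g$ is strongly dissipative at infinity and may have any number of stable zeros. The coefficient $\sigma$ is bounded away from zero, may grow super-linearly, and need not be small or close to a constant. We prove that if $h<h'$, then every stationary solution for $h$ lies below every stationary solution for $h'$. Hence, for all but countably many $h$, the equation has exactly one invariant measure, and all solutions approach one stationary solution, uniformly in the initial data. The proof uses neither reversibility nor a contraction estimate. Its main tool is an adapted translation of the solution.
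\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the invariant measures of the following stochastic partial differential equation (SPDE) on the whole line:
\begin{equation}\label{eq:main}
\partial_tu=u_{xx}+g(u)+h+\sigma(u)\dot F,\quad (t,x)\in\bR_+\times\bR;\qquad u(0,\cdot)=u_0 .
\end{equation}
Here $h\in\bR$ is a constant external field, and $\dot F$ is a Gaussian noise which is white in time and homogeneous in space. A typical example is
\begin{equation}\label{eq:example}
g(u)=u-u^3,\qquad \sigma(u)=\lambda(1+u^2)^{(1+\gamma)/2},\qquad \lambda>0,\quad \gamma<1/2,
\end{equation}
with space-time white noise.

Much is known about the solvability of stochastic reaction-diffusion equations (SRDEs) such as \eqref{eq:main}. Cerrai \cite{Cer} treated polynomial $g$ and linearly growing $\sigma$. A super-linear $\sigma$ can cause blow-up \cite{Mue00}, and Salins \cite{Sal} showed on bounded domains that strong dissipativity prevents it. Han and Yi \cite{HY} obtained a result of this kind on $\bR^d$ for integrable initial data. Once blow-up is excluded, one wants to know whether the solution forgets its initial data. In finite volume this is a classical subject; see \cite{Mue93}, and \cite{KKMS} for the case $\sigma(0)=0$. On unbounded domains, invariant measures were constructed in \cite{EH,AM,MSY}. In a recent work, Shang, Zhai, and Zhang \cite{SZZ} used comparison principles to obtain ergodicity and exponential mixing for a class of SRDEs on the line with multiplicative white noise. As far as we know, the uniqueness results for SRDEs in infinite volume rest either on a contraction between solutions or on a Gibbs structure, as in \cite{Fun}. Neither is available for \eqref{eq:example} in general.

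When $g$ has several stable zeros, uniqueness in infinite volume is a question about phase transitions. For a reversible system, convexity of the free energy shows that phases of different densities coexist for at most countably many values of the field. This is a form of the Gibbs phase rule. Without reversibility the rule can fail. Toom's order-preserving automaton on $\bZ^2$ has two phases on an open set of parameters \cite{Toom,BG}, and G\'acs \cite{Gacs} built an automaton on $\bZ$ with the same property. In the positive direction, Gray \cite{Gray} proved ergodicity for order-preserving nearest-neighbor spin systems on $\bZ$ with positive rates. His proof depends on the fact that, with two states per site, an interface is a single point. An SPDE has no such interfaces.

We prove the phase rule for \eqref{eq:main}. The equation has a minimal and a maximal stationary solution $u_h^-\le u_h^+$, and Theorem \ref{thm:main} states that
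\begin{equation}\label{eq:order}
u_h^+\le u_{h'}^-\qquad\text{whenever }h<h'.
\end{equation}
Thus there is no hysteresis, however deep the wells of $g$ are and whatever the strength of the noise is. It follows that \eqref{eq:main} is uniquely ergodic for every $h$ outside a countable set, and that every solution synchronizes with the stationary one. No growth condition is imposed on the initial data. To our knowledge, this is the first uniqueness theorem in infinite volume that covers arbitrary multi-well reaction terms together with general nondegenerate multiplicative noise. We do not prove that the exceptional set is empty (see Remark \ref{rmk:scope}).

We now describe the proof. We strengthen the equation by a small \emph{dilation}: at integer times, $u(x)$ is replaced by $\delta+\sup_{|y|\le\delta}u(x+y)$. A small dilation raises the minimal solution less than a given increase of $h$ does (Proposition \ref{prop:removal}). This is shown by a local modification argument in the spirit of Aizenman and Grimmett \cite{AG}. On the other hand, a dilated solution dominates every solution that is translated along a slow adapted path. We can therefore \emph{steer} the point at which the order of two solutions breaks down towards a prescribed target. The key estimate (Lemma \ref{lem:steering}) shows that if such a point survives for a long time, then the order of two slightly modified solutions fails on a set of positive density. This turns approximate inequalities between solutions into exact ones, and gives a substitute for Gray's interfaces. A block construction, as in \cite{BeG}, then shows that droplets of any phase which resists invasion grow forever (Proposition \ref{prop:droplet}). Two applications of this fact yield \eqref{eq:order}.

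Section \ref{sec:preliminaries} contains the definitions and some general tools. The main results are stated in Section \ref{sec:main} and proved in Section \ref{sec:proof}.

We close with notation. We write $y_\pm=\max\{\pm y,0\}$ and $(y,\psi)=\int y\psi\,dx$, and $|A|$ is the Lebesgue measure of $A$. On $\bZ^2$ we use the maximum norm. The positive constants $N$ and $c$ may change at each occurrence. A bound $N_pH^{-p}$ is asserted for every $p\ge1$. An event holds \emph{with high probability} if its probability tends to one as the time horizon $T$ tends to infinity.

\section{Preliminaries}\label{sec:preliminaries}

Let $W$ be a space-time white noise on $\bR\times\bR$ with respect to a filtration $\{\cF_t\}_{t\in\bR}$ satisfying the usual conditions.

\begin{assumption}\label{ass:noise}
We have $F=\rho*W$, with convolution in $x$, and one of the following holds.
\begin{enumerate}[(i)]
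\item $\rho=\delta_0$. In this case we set $\kappa=1/2$.
\item $\rho$ is a bounded even probability density supported in $[-1/2,1/2]$. In this case we set $\kappa=1$.
\end{enumerate}
\end{assumption}

In case (ii) the correlation function $\rho*\rho$ is bounded. In both cases $\|\rho*\psi\|_{L_2}\le\|\psi\|_{L_2}$, so the usual moment bounds for white noise integrals apply to $F$.

\begin{definition}\label{def:solution}
Let $I$ be an open interval. A \emph{field} on $[s,t]\times I$ is an adapted process $y$ which almost surely is continuous on $(s,t]\times I$, is locally bounded on $[s,t]\times I$, and satisfies $y(r)\to y(s)$ in $L_{1,loc}(I)$ as $r\downarrow s$. For predictable, locally bounded $b$ and $\varsigma$, we write
\begin{equation}\label{eq:sub}
dy\le(y_{xx}+b)\,dt+\varsigma\,dF
\end{equation}
if, for each nonnegative $\psi\in C_c^\infty(I)$, the process
$$
r\mapsto(y(r),\psi)-\int_s^r\big[(y,\psi'')+(b,\psi)\big]dr'-\int_s^r\!\!\int\psi\varsigma\,F(dr',dx)
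$$
is nonincreasing. The relations $\ge$ and $=$ are defined in the same way. If equality holds with $\varsigma=\sigma(y)$, we call $y$ a \emph{solution with drift $b$}. A solution on $\bR\times\bR$ is called \emph{entire}.
\end{definition}

\begin{remark}[Locality]\label{rmk:local}
Definition \ref{def:solution} involves only the part of $W$ within distance $1/2$ of $(s,t)\times I$. Our local estimates hold for any filtration in which this part is a white noise. In particular, they hold conditionally on $\cF_s$ and on the rest of $W$.

We shall also use the following device. Let $\cG$ be generated by a part of the noise, and let $E$ be an event. Let $E_1,E_2,\dots$ be the copies of $E$ obtained by resampling all the remaining noise independently. Up to null sets, $\bigcap_mE_m=\{\bP(E\mid\cG)=1\}$. This event belongs to $\cG$ and is contained in $E$. We call it the \emph{$\cG$-core} of $E$. Its probability can be estimated by any bound that is uniform over countable families of local solutions.
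\end{remark}

The next lemma is a local Kato inequality. The approximation in its proof is the one used for the comparison theorem in \cite{DMP}.

\begin{lemma}\label{lem:kato}
Let $u_1,\dots,u_m$ be fields with $du_k=(u_{kxx}+b_k)dt+\varsigma_kdF$. Suppose that $|\varsigma_k-\varsigma_l|\le B|u_k-u_l|$ for a predictable, locally bounded $B$. Then $y=\max_ku_k$ satisfies \eqref{eq:sub}, where $b=\max\{b_k:u_k=y\}$ and $\varsigma=\varsigma_k$ on $\{u_k=y\}$. The symmetric statement holds for the minimum.
\end{lemma}

\begin{proof}
Fix $\psi$, and take $\chi\in C_c^\infty(I)$ with $\chi=1$ near the support of $\psi$. By stopping, we may assume that all the given processes are bounded by a constant $M$ on the support of $\chi$. Put
$$
\tilde u_k=\chi u_k,\qquad \tilde b_k=\chi b_k+\chi''u_k-2(\chi'u_k)_x,\qquad S(\xi)=1_{\chi\ne0}\min_k\big(\chi\varsigma_k+M|\xi-\tilde u_k|\big).
$$
Then $S$ is $M$-Lipschitz, $\tilde b_k$ is bounded in $H^{-1}(\bR)$, and $d\tilde u_k=(\tilde u_{kxx}+\tilde b_k)dt+S(\tilde u_k)dF$ on $\bR$. Expand $W$ in an orthonormal basis of $L_2(\bR)$ consisting of bounded functions. Let $u_k^n$ solve the last equation with only the first $n$ modes of $W$. The mild formulation shows that $e_n(t)=\bE\|u_k^n(t)-\tilde u_k(t)\|_{L_2}^2$ satisfies
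$$
e_n(t)\le N\int_s^t(t-r)^{-1/2}e_n(r)\,dr+o(1),
$$
where the last term tends to zero boundedly. Hence $e_n\to0$.

Since $u_k^n\in L_2(\Omega\times(s,t);H^1)$, we may apply It\^o's formula to $\big(\eta\log\sum_ke^{u_k^n/\eta},\psi\big)$. By convexity, the term that is quadratic in the gradients is nonpositive. The It\^o correction is at most
$$
N_n\eta^{-1}\sum_{k,l}\big(e^{-|u_k^n-u_l^n|/\eta}|u_k^n-u_l^n|^2,\psi\big)\le N_n\eta .
$$
Letting $\eta\downarrow0$ proves the claim for $\max_ku_k^n$. Now let $n\to\infty$ along an almost everywhere convergent subsequence. Fatou's lemma handles the drift, because an index that is maximizing for infinitely many $n$ is maximizing in the limit.
\end{proof}

\begin{lemma}\label{lem:interior}
Let $Q=(\frac12,1)\times(-4,4)$, $Q'=[\frac34,1]\times[-3,3]$, and $p\ge8$. If $y\ge0$ satisfies \eqref{eq:sub} in $Q$, then
$$
\bE\sup_{Q'}|y|^p\le N_p\,\bE\int_Q\big(|y|^p+|b|^p+|\varsigma|^p\big).
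$$
If equality holds in \eqref{eq:sub}, no sign condition is needed, and the supremum may be replaced by a H\"older norm.
\end{lemma}

\begin{proof}
Let $dZ=(Z_{xx}+b1_Q)dt+\varsigma1_QdF$ on $\bR$ with zero initial data. As $p>6$, the $p$-th moment of a H\"older norm of $Z$ is bounded by the right-hand side (see \cite[Sections 7 and 8]{Kry}). The function $y-Z$ is subcaloric in $Q$, and caloric in the case of equality. It remains to apply the classical interior estimates.
\end{proof}

We finish with two known results. The first is the weak type inequality for the ergodic square function \cite{JOR}, applied to the increments of a finite sequence. The second follows from \cite{LSS} and the contour estimate for oriented percolation \cite{Dur}.

\begin{theorem}\label{thm:known}
\begin{enumerate}[(i)]
\item Let $\ell_0,\dots,\ell_T\in\bR$ and $A_k(t)=2^{-k}(\ell_t-\ell_{t-2^k})$. Call $t$ \emph{$J$-regular} if
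$$
\sum_{k\ge0:\,2^{k+1}\le t}|A_k(t)-A_{k+1}(t)|^2\le J^2 .
$$
The number of $t\le T$ that are not $J$-regular is at most $NJ^{-1}\sum_n|\ell_{n+1}-\ell_n|$, where $N$ is an absolute constant.
\item Fix $R$. Suppose that each site of $\bZ^2$ is good with probability at least $1-\eta$, and that sets of sites at distance greater than $R$ are independent. With probability tending to one as $\eta\to0$, there are good sites $(k,j_k)$, $k\le0$, with $j_0=0$ and $|j_k-j_{k-1}|=1$.
\end{enumerate}
\end{theorem}

\section{Main results}\label{sec:main}

We make the following assumption on the coefficients. Assumptions \ref{ass:noise} and \ref{ass:coeff} are in force from now on.

\begin{assumption}\label{ass:coeff}
The functions $g$ and $\sigma$ belong to $C^1(\bR)$. There are $K\ge1$, $\beta>0$, and $0\le\gamma<\kappa\beta/2$ such that $\sigma(0)\le K$ and, for all $\xi\in\bR$,
$$
g'(\xi)\le K-K^{-1}|\xi|^\beta,\quad |g(\xi)|\le K(1+|\xi|)^{1+\beta},\quad \sigma(\xi)\ge K^{-1},\quad|\sigma'(\xi)|\le K(1+|\xi|)^\gamma .
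$$
\end{assumption}

Since $K$ is arbitrary, $g$ is unrestricted on bounded sets. For instance, $g$ may be any polynomial of odd degree at least three with negative leading coefficient. Our first result introduces the extremal solutions.

\begin{theorem}\label{thm:wp}
For every $h\in\bR$ and every locally bounded Borel function $u_0$, equation \eqref{eq:main} has a unique solution. Moreover, there are entire solutions $u_h^-\le u_h^+$ between which every entire solution lies. They are measurable functions of $W$ and commute with space-time translations and with the reflection $x\mapsto-x$.
\end{theorem}

The laws of $u_h^\pm(0,\cdot)$ are invariant measures on $C(\bR)$, which carries the topology of locally uniform convergence. Our main result is the following.

\begin{theorem}\label{thm:main}
\begin{enumerate}[(i)]
\item If $h<h'$, then $u_h^+\le u_{h'}^-$ almost surely.
\item The set $E=\{h:\bP(u_h^-\ne u_h^+)>0\}$ is at most countable.
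\item If $h\notin E$, then \eqref{eq:main} has exactly one invariant probability measure on $C(\bR)$. Furthermore, for every $p\ge1$,
\begin{equation}\label{eq:conv}
\lim_{t\to\infty}\ \sup_{u_0}\ \sup_{x\in\bR}\ \bE\sup_{|y-x|\le1}|u(t,y)-u_h^+(t,y)|^p=0,
\end{equation}
where $u_0$ ranges over all locally bounded Borel functions.
\end{enumerate}
\end{theorem}

\begin{remark}[Comparison with \cite{HY} and \cite{Sal}]
For white noise our growth condition is $\gamma<\beta/4$. This is the range of \cite{Sal}, and it contains the range $\gamma<(1+\beta)/6$ of \cite{HY} when $\beta\ge2$. The theory in \cite{HY} requires $u_0\in L_1$ and so does not reach spatially homogeneous states. It does allow higher dimensions and random coefficients, which we do not treat. The noise coefficient in \cite{HY} vanishes at zero, whereas we need a nondegenerate noise to create droplets of a new phase.
\end{remark}

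\begin{remark}\label{rmk:scope}
We expect that $E$ is empty, but we cannot prove it. The proof always gives up a small amount of the field. It therefore does not decide uniqueness at a prescribed value, such as $h=0$ in \eqref{eq:example}, and it gives no rate in \eqref{eq:conv}. The next corollary reduces uniqueness at any given $h$ to the continuity of a single monotone function.
\end{remark}

\begin{corollary}\label{cor:jump}
For every $h$, almost surely $u_k^+\to u_h^+$ as $k\downarrow h$ and $u_k^+\to u_h^-$ as $k\uparrow h$ along rationals. Consequently, \eqref{eq:main} has a unique invariant measure if and only if the nondecreasing function $k\mapsto\bE u_k^+(0,0)$ is continuous at $h$.
\end{corollary}

\begin{proof}
Both limits are monotone, so they are entire solutions with field $h$, and the expectations converge (see the paragraph after Lemma \ref{lem:universal}). By Theorem \ref{thm:main}(i), the first limit is at least $u_h^+$ and the second is at most $u_h^-$. Extremality gives equality in both cases. Now apply Theorem \ref{thm:main}(iii).
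\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

In Section \ref{sub:local} we prove bounds that do not depend on the initial or boundary data, and we deduce Theorem \ref{thm:wp}. Section \ref{sub:dilation} introduces the dilated equation and compares it with \eqref{eq:main}. Section \ref{sub:steering} contains the steering argument, and Section \ref{sub:droplet} the block construction. The proof is completed in Section \ref{sub:end}. Throughout, we set
$$
\varphi=\tanh,\qquad m^\pm(h)=\bE\varphi(u_h^\pm(0,0)).
$$

\subsection{Local bounds and well-posedness}\label{sub:local}

A drift $b(t,x,\xi)=g(\xi)+h(t,x)+k(t,x)\sigma(\xi)$ with bounded nonrandom $h$ and $k$ is called \emph{admissible}. By Assumption \ref{ass:coeff}, it satisfies $|b-g|\le N\sigma$ and
\begin{equation}\label{eq:onesided}
b(t,x,\xi)-b(t,x,\xi')\le\big[N-c(1+|\xi|+|\xi'|)^\beta\big](\xi-\xi')\qquad\text{for }\xi>\xi'.
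\end{equation}
Fix $\nu\in(\gamma/\kappa,\beta/2)$. In the next two lemmas, $I$ is an interval of length at most $20$ and $C\ge1$ is a given constant.

\begin{lemma}\label{lem:barrier}
Let $y$ satisfy \eqref{eq:sub} on $[0,1]\times I$. Let $H\ge1$ and $r=H^{-\nu}$. Outside an event of probability $N_pH^{-p}$, the following holds for every box $Q=[(t_0-r^2)_+,t_0]\times[x_0-r,x_0+r]\subset[0,1]\times I$. Suppose that on $Q$
$$
y\le CH,\qquad|\varsigma|\le CH^{1+\gamma},\qquad b\le-C^{-1}H^{1+\beta}\ \text{ wherever }y\ge H/2,
$$
and that $y\le H/2$ on $Q\cap\{t=0\}$. Then $y(t_0,x_0)\le H$.
\end{lemma}

\begin{proof}
We may assume that $H$ is large. Let $Z(0)=0$ and
$$
dZ=(Z_{xx}-r^{-2}Z)dt+\varsigma1_I1_{|\varsigma|\le CH^{1+\gamma}}dF .
$$
By parabolic scaling and Kolmogorov's criterion, the supremum of $|Z|$ over one box of size $r^2\times r$ has $L_p(\Omega)$-norm at most $N_pH^{1+\gamma}r^\kappa$. We cover $[0,1]\times I$ by $Nr^{-3}$ such boxes. Since $\gamma<\kappa\nu$, we get $|Z|\le H/8$ there outside an event of probability $N_pH^{-p}$. Consider on $Q$ the function
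$$
Y=y-Z-\tfrac34H-2CHr^{-2}\big(|x-x_0|^2+t_0-t\big).
$$
It is negative on the parabolic boundary. Where $Y>0$ we have $y\ge H/2$, and hence $Y_t-Y_{xx}\le-C^{-1}H^{1+\beta}+NH^{1+2\nu}<0$ in the sense of distributions. The maximum principle gives $Y\le0$.
\end{proof}

For additive noise, bounds of the next type appear in \cite{MW}. We use a doubling argument as in \cite{PQS}. Let $I'$ be the set of points of $I$ at distance at least $1$ from its endpoints.

\begin{lemma}\label{lem:universal}
There is a constant $N_1$ with the following property. Let $H\ge1$, and let $\underline u\le\overline u$ be fields on $[0,1]\times I$ with
\begin{align*}
d\overline u&\le\big(\overline u_{xx}+g(\overline u)+C\sigma(\overline u)+CH^{1+\beta}\big)dt+\sigma(\overline u)dF,\\
d\underline u&\ge\big(\underline u_{xx}+g(\underline u)-C\sigma(\underline u)-CH^{1+\beta}\big)dt+\sigma(\underline u)dF .
\end{align*}
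Put $M=|\overline u|\vee|\underline u|$. Outside an event of probability $N_pH^{-p}$, we have $M\le N_1H$ on $[\frac14,1]\times I'$, and also on $[0,1]\times I'$ if $M(0,\cdot)\le2H$.
\end{lemma}

\begin{proof}
Note that $M=\overline u\vee(-\underline u)$. Put $H_j=2^jN_1H$ with $N_1$ large, so that $\sum_jH_j^{-\nu}<1/4$. Discard the exceptional events of Lemma \ref{lem:barrier} for $\overline u$ and $-\underline u$ at all levels $H_j$. Suppose that $M>H_j$ at a point $P_j$. If $M\le2H_j$ held on the box of radius $H_j^{-\nu}$ with top center $P_j$, then Lemma \ref{lem:barrier} would give $M(P_j)\le H_j$. So this box contains a point $P_{j+1}$ at which $M>H_{j+1}$. If $P_0$ lies in the region in question, all the points $P_j$ stay in a compact subset of $[0,1]\times I$. In the first case no box reaches $t=0$. This contradicts the local boundedness of $M$.
\end{proof}

By Lemma \ref{lem:kato}, this applies to the maximum and the minimum of finitely many solutions with $|b-g|\le C\sigma$. The constants do not depend on the number of solutions, so the bound holds simultaneously for any countable family. Together with Lemma \ref{lem:interior}, it bounds all moments of the interior H\"older norms of a solution, uniformly in the data. We can therefore pass to the limit in the weak formulation: in the interior, a monotone limit of solutions with uniformly admissible, convergent drifts is a solution. By Dini's theorem the convergence is locally uniform.

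The test function in the next proof goes back to Brezis \cite{Bre}.

\begin{lemma}\label{lem:comparison}
Let $b$ be admissible.
\begin{enumerate}[(i)]
\item Let $u$ and $v$ be solutions in a neighborhood of a closed, possibly unbounded, interval $I$. Suppose that up to a stopping time $\tau$ their drifts are at most $b(u)$ and at least $b(v)$, respectively. Almost surely, if $u\le v$ initially on $I$ and at the finite endpoints of $I$ up to a time $t\le\tau$, then $u(t)\le v(t)$ on $I$.
\item Let $R\ge10$, and let $u,v_1,v_2,\dots$ be solutions with drift $b$ on $[0,1]\times(-R,R)$. Then $w=(u-\inf_kv_k)_+$ satisfies
\begin{equation}\label{eq:stability}
\bE\Big[\sup_{|x|\le3}w(1,x)\,\Big|\,\cF_0\Big]\le N\Big(\int_{-R}^Rw(0,x)\,dx+e^{-R/2}\Big)^{1/16}.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to consider finitely many $v_k$. Since $w=u-\min\{u,v_1,v_2,\dots\}$, Lemma \ref{lem:kato} and \eqref{eq:onesided} give
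$$
dw\le(w_{xx}+Nw-cw^{1+\beta})dt+\varsigma\,dF,\qquad|\varsigma|\le N(1+|u|+w)^\gamma w .
$$
Take $\zeta\in C_c^\infty(-1,1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac12,\frac12]$. Put $\psi_R(x)=\zeta(x/R)^m/\cosh x$ with an integer $m\ge2(1+\beta)/\beta$. Young's inequality gives $(w,\psi_R'')\le N(w,\psi_R)+c(w^{1+\beta},\psi_R)+Ne^{-R/2}$. By localization and Gr\"onwall's inequality,
\begin{equation}\label{eq:L1}
\bE\big[(w(t\wedge\tau),\psi_R)\mid\cF_0\big]\le e^{Nt}\big((w(0),\psi_R)+e^{-R/2}\big).
\end{equation}
Part (ii) follows from Lemma \ref{lem:interior} with $p=8$, the Cauchy--Schwarz inequality, \eqref{eq:L1}, and the moment bounds of Lemma \ref{lem:universal}.

For (i), we also stop when the order first fails at an endpoint. Multiply $\psi_R$ by $1\wedge\eta^{-1}(\operatorname{dist}(x,I^c)-\eta')_+$, and let $\eta'\downarrow0$ and then $\eta\downarrow0$. The additional terms have a nonpositive upper limit, since $w$ is nonnegative and continuous and vanishes at the endpoints. Thus \eqref{eq:L1} holds with $\psi_R1_I$ in place of $\psi_R$. Let $R\to\infty$.
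\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:wp}}]
We allow any admissible drift. Uniqueness follows from Lemma \ref{lem:comparison}(i). For existence, multiply $u_0$ and $\sigma$ by $1_{[-R,R]}(x)$. The coefficients are locally Lipschitz, so a solution exists until its supremum norm explodes. The proof of Lemma \ref{lem:universal} uses only the bound $|\varsigma|\le\sigma(u)$ and is valid up to any stopping time. It excludes explosion on $[-R-1,R+1]$, and the maximum principle excludes it elsewhere. By \eqref{eq:L1}, these solutions converge in probability in $L_{1,loc}$ as $R\to\infty$. Lemmas \ref{lem:universal} and \ref{lem:interior} give local bounds that are uniform in $R$, so the limit is a solution.

Write $\Phi_{s,t}u_0$ for the solution started from $u_0$ at time $s$. By conditioning, $u_0$ may be $\cF_s$-measurable, and uniqueness gives the flow and Markov properties. Put $\Phi_{s,t}(\pm\infty)=\lim_{M\to\infty}\Phi_{s,t}(\pm M)$. By \eqref{eq:L1},
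\begin{equation}\label{eq:sandwich}
\Phi_{s,t}(-\infty)\le\Phi_{s,t}u_0\le\Phi_{s,t}(+\infty)\qquad\text{for every }u_0 .
\end{equation}
Hence $\Phi_{s,t}(\pm\infty)$ is monotone in $s$. The limits $u^\pm(t)=\lim_{s\to-\infty}\Phi_{s,t}(\pm\infty)$ have all the stated properties.
\end{proof}

\subsection{The dilated equation}\label{sub:dilation}

Until Section \ref{sub:end} we fix $h$ and omit it from the notation. For $a\in[0,1]$, set
$$
D_au(x)=a+\sup_{|y|\le a}u(x+y).
$$
A solution of the \emph{$a$-dilated equation} solves \eqref{eq:main} between integer times and satisfies $u(n)=D_au(n-)$ for $n\in\bZ$. We denote its flow by $\Phi^a_{s,t}$ and write $\Phi_t^a=\Phi_{0,t}^a$. The flow is nondecreasing in the data and in $a$. As before, there is a minimal entire solution $u^{-,a}$. The aim of this subsection is the following result.

\begin{proposition}\label{prop:removal}
For every $\ep\in(0,1)$, we have $\lim_{\delta\downarrow0}\bE\varphi(u^{-,\delta}(0,0))\le m^-(h+\ep)$.
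\end{proposition}

The difficulty is that on rare sets the solution oscillates too much for the field to compensate the dilation. We shall surround such places by a ring on which a shift of the noise overrides everything that happens inside.

For $i=(n,j)\in\bZ^2$, the \emph{cell} $i$ is $[n-1,n)\times[j,j+1)$. A \emph{solution near $i$} is a process which is a solution on $[n-2,n-1)\times(j-6,j+7)$ and on $[n-1,n)\times(j-6,j+7)$, has left limits at $n-1$ and $n$, and satisfies $-D_1(-u)\le u(n-1)\le D_1u$, where the outer terms are evaluated just before time $n-1$. This notion involves $W$ only on the cells within distance $7$ of $i$.

\begin{lemma}\label{lem:cell}
There is a constant $N_2$ with the following property. Consider a countable family of solutions near $i=(n,j)$, and let $C,H\ge1$. Outside an event of probability $N_{p,C}H^{-p}$, the following hold on $[n-1,n)\times[j-1,j+2]$.
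\begin{enumerate}[(i)]
\item Every member whose drift satisfies $|b-g(u)|\le C\sigma(u)$ has $|u|\le H$.
\item Every member whose drift satisfies $\pm(b-g(u))\ge N_2H^{1+\beta}$ has $\pm u\ge H$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply Lemma \ref{lem:universal} on each of the two time intervals. For (ii), it suffices to treat the plus sign and finite families.

Consider first solutions on $[0,1]\times I$ with drifts at least $g+AH^{1+\beta}$. Let $\overline u$ be a solution with exactly this drift and with initial value $2H$. Let $\underline u$ be the minimum of $\overline u$ and the given solutions. Lemma \ref{lem:universal} gives $|\underline u|\le NH$ on $[\frac14,1]\times I'$. If all the given solutions start above $2H$, the same bound holds on $[0,1]\times I'$. Since $g\ge-NH^{1+\beta}$ on $(-\infty,3H/2]$, we can fix $A$ so that the drift of $y=2H-\underline u$ is at most $-H^{1+\beta}$ wherever $y\ge H/2$. Lemma \ref{lem:barrier} now gives $\underline u\ge H$ at distance at least $2$ from the endpoints of $I$. This holds at time $1$ in general, and at all times if the solutions start above $2H$.

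Apply this with $3H$ in place of $H$ on $[n-2,n-1)$, and then with $H$ on $[n-1,n)$.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{prop:removal}}]
Let $\ep'\in(0,1)$ be small. Let $S$ be a finite set of cells contained in $\{t<0\}$, and let $k$ be a bounded function that is constant on cells. Denote by $u_{S,k}$ the minimal entire solution of the equation with drift
$$
g+h+1_{S^c}(\ep-\ep'\sigma)+(\rho*k)\sigma,
$$
in which $D_\delta$ acts only on the segments $\{n\}\times[j,j+1)$ with $(n,j)\in S$. Put $\Psi_{S,k}=\varphi(u_{S,k}(0,0))$. It is nondecreasing in $k$. For compactly supported $a$, uniqueness gives
\begin{equation}\label{eq:shift}
\Psi_{S,k+a}(W)=\Psi_{S,k}(W+a).
\end{equation}
In Steps 1--3 we assume that $0\le k\le\ep'$, we fix $i=(n,j)\in S$, and we write $S'=S\setminus\{i\}$. Unless indicated, constants do not depend on $S,k,i,\delta$, or $\ep'$.

\smallskip
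\emph{(Step 1). (One cell).} The processes $u=u_{S,k}$ and $u'=u_{S',k}$ agree up to time $n-1$. Let $B$ be the event that $u(n)\le u'(n)$ fails somewhere. We claim that, for $\delta\le\delta_0(\ep,\ep')$,
\begin{equation}\label{eq:fail}
\bP\big(B\mid W\text{ on the cells at distance}>12\text{ from }i\big)\le\theta:=N\ep'^4 .
\end{equation}
By Remark \ref{rmk:local}, the local estimates below hold under this conditioning.

Take $M=c\,\ep'^{-1/(1+\gamma)}$ such that $\ep'\sigma\le\ep/2$ on $[-M,M]$. Let $\tau$ be the first time after $n-1$ at which $|u|$ or $|u'|$ exceeds $M$ on $[j-1,j+2]$. By Lemma \ref{lem:cell}(i), the event $\{\tau<n\}$ has probability at most $N\ep'^4$. Before $\tau\wedge n$, the difference $w=u'-u$ is nonnegative on $\bR$ by Lemma \ref{lem:comparison}(i). On $(j-1,j+2)$ it satisfies
$$
dw=(w_{xx}+A_1w+e)dt+A_2w\,dF,\qquad|A_1|+|A_2|\le N_M,\qquad e\ge\tfrac\ep21_{[j,j+1)} .
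$$
Extend $A_1$ and $A_2$ by zero. For small $s>0$, let $w^0$ solve this linear equation on $[n-s,n]\times\bR$ with $e=\frac\ep21_{[j,j+1)}$ and $w^0(n-s)=-\ep s/16$. Let $w^1$ solve the same problem with $A_1=A_2=0$. For small $s$, we have $w^1(n)\ge\ep s/8$ on $[j,j+1]$, and $w^1\le-\ep s/32$ at $x=j-\frac12$ and $x=j+\frac32$. All $L_p(\Omega)$-norms of $w^0(t,x)$ are $O(s)$. Hence the supremum of $|w^0-w^1|$ over $[n-s,n]\times[j-1,j+2]$ has expectation at most $N_Ms^{9/8}$. The proof of Lemma \ref{lem:comparison}(i) applies to $(w^0-w)_+$ on $[j-\frac12,j+\frac32]$. We can thus fix $s=s(\ep,\ep')$ so that
$$
w(n-)\ge\ep s/16\quad\text{on }[j,j+1]
$$
outside a further event of probability $\ep'^4$. Finally, by the H\"older bounds, $D_\delta u(n-)-u(n-)\le\ep s/16$ on $[j,j+1]$ with probability at least $1-\ep'^4$ if $\delta$ is small. This proves \eqref{eq:fail}.

\smallskip
\emph{(Step 2). (Rings).} For $r\ge1$, let $\Gamma_r$ be the ring of cells at distance $20r$ from $i$. Let $W^r$ be obtained from $W$ by resampling it on the cells within distance $20r-8$ of $i$. For a cell $l$, let $U_l$ be the union of the cells within distance $7$ of $l$. To a vector $\lambda=(\lambda_l)_{l\in\Gamma_r}$ of positive integers we associate $a_\lambda=\sum_l\lambda_l1_{U_l}$. Let $v_\lambda^\pm$ be the process $u_{S',k\pm a_\lambda}$ driven by $W^r$.

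For $l\in\Gamma_r$, the processes $u,u',v_\lambda^\pm$ are driven by the same noise on $U_l$. Apply Lemma \ref{lem:cell} to them and pass to cores as in Remark \ref{rmk:local}. Since $\sigma\ge K^{-1}$, we obtain a positive integer $\Lambda_l$, determined by $W|_{U_l}$ and with $\bE\Lambda_l^4\le N$, such that
\begin{equation}\label{eq:shield}
v_\lambda^-\le u,u'\le v_\lambda^+\quad\text{on the cell $l$, whenever }\lambda_l\ge\Lambda_l .
\end{equation}
We enlarge $\Lambda_l$ so that it also bounds $|W(1_{l'})|$ for every cell $l'\subset U_l$.

Suppose that $\lambda_l=\Lambda_l$ for all $l\in\Gamma_r$. Then the inequalities in \eqref{eq:shield} extend to the exterior of the ring. Indeed, before the bottom row they hold by comparison on $\bR$. Along the sides they hold by Lemma \ref{lem:comparison}(i) on the two exterior half-lines, and they survive the dilations because the ring has width $1\ge\delta$. At the end of the top row they hold on all of $\bR$, and then they persist.

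Call $\Gamma_r$ \emph{good} if $\sum_{l\in\Gamma_r}\Lambda_l^2\le N_3r$. The variables $\Lambda_l$ have a finite range of dependence. So, for a large constant $N_3$, Chebyshev's inequality shows that $\Gamma_r$ fails to be good with probability at most $N/r$. Different rings are independent. Hence the event $B_r$ that none of $\Gamma_1,\dots,\Gamma_{r-1}$ is good has probability at most $\pi_r:=N^{r-1}/(r-1)!$. Since $B_r$ is independent of $W^r$, \eqref{eq:fail} gives
\begin{equation}\label{eq:CS}
\bP(B\cap B_r\mid W^r)\le\sqrt{\theta\pi_r}.
\end{equation}
Outside $B$ we have $\Psi_{S,k}\le\Psi_{S',k}$. On $B$ we decompose according to the first good ring and the values of $\Lambda$ on it. If $|i|>20r+2$, then $(0,0)$ lies in the exterior of $\Gamma_r$. Therefore
\begin{equation}\label{eq:decomp}
\bE(\Psi_{S,k}-\Psi_{S',k})\le\sum_r\sqrt{\theta\pi_r}\Big(2\cdot1_{|i|\le20r+2}+\sum_\lambda\bE\big[1_{\Lambda|_{\Gamma_r}=\lambda}(\Psi_{S',k+a_\lambda}-\Psi_{S',k-a_\lambda})\big]\Big).
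\end{equation}
Here we used \eqref{eq:CS} and the fact that $W^r$ has the law of $W$. The inner sum runs over the vectors with $\sum_l\lambda_l^2\le N_3r$, and there are at most $e^{Nr}$ of them.

\smallskip
\emph{(Step 3). (Shift of the noise).} Let $e_i$ equal $2^{-|l-i|}$ on the cell $l$. For $\eta\in(0,1]$, put $\Theta=\Psi_{S',k+\eta e_i}-\Psi_{S',k}\ge0$. Fix $\lambda$ as in \eqref{eq:decomp} and write $a=a_\lambda$. Then $\|a\|_{L_2}^2\le Nr$, and $|W(a)|\le Nr$ on $\{\Lambda|_{\Gamma_r}=\lambda\}$. Divide the segment from $-a$ to $a$ into at most $e^{Nr}/\eta$ equal steps, each bounded by $\eta e_i$. By monotonicity and \eqref{eq:shift}, the increment of $\Psi_{S',\cdot}$ over the step that starts at $\alpha a$ is at most $\Theta(W+\alpha a)$. For $|\alpha|\le1$, the Cameron--Martin formula gives
$$
\bE\big[1_{|W(a)|\le Nr}\,\Theta(W+\alpha a)\big]\le e^{N'r}\bE\Theta .
$$
Since $\pi_r$ decays faster than any exponential, \eqref{eq:decomp} becomes
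$$
\bE(\Psi_{S,k}-\Psi_{S',k})\le N_4\sqrt\theta\,\eta^{-1}\bE\Theta+N\sqrt\theta\,2^{-|i|}.
$$
With $\eta=N_4\sqrt\theta$ this reads
\begin{equation}\label{eq:switch}
\bE\Psi_{S,k}\le\bE\Psi_{S',k+\eta e_i}+N\sqrt\theta\,2^{-|i|}.
\end{equation}

\emph{(Step 4). (Conclusion).} For small $\ep'$ we have $\eta\sum_ie_i\le N\ep'^2\le\ep'$. We can therefore start from $k=0$ and remove the cells of $S$ one at a time by \eqref{eq:switch}. At the end there is no dilation, and the drift is at most $g+h+\ep$. Hence
$$
\bE\Psi_{S,0}\le m^-(h+\ep)+N\ep'^2 .
$$
Take for $S$ the cells in $[-T,0)\times[-R,R)$. By \eqref{eq:stability}, the difference between $u_{S,0}(0,0)$ and $(\Phi^\delta_{-T,0}u_{S,0}(-T))(0)$ tends to zero in probability as $R\to\infty$. The second quantity is at least $(\Phi_{-T,0}^\delta(-\infty))(0)$. Let $R\to\infty$, $T\to\infty$, $\delta\downarrow0$, and $\ep'\downarrow0$ in this order.
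\end{proof}

\subsection{Steering}\label{sub:steering}

In this subsection and the next, $\delta\in(0,1/16]$ is fixed, constants may depend on it, and times are integers. All initial data are piecewise continuous. We first show that an extra dilation gives a finite speed of propagation.

\begin{lemma}\label{lem:speed}
There is a constant $N_0\ge1$ with the following property. Let $u$ solve the $a$-dilated equation, and let $v_1,v_2,\dots$ solve the $a'$-dilated equation, where $a+\delta\le a'\le1$. Suppose that their noises $F$ agree on $(0,T)\times(x_1,x_2)$, where $-\infty\le x_1<x_2\le\infty$. On the event that $u(0)\le\inf_kv_k(0)$ on $(x_1,x_2)$, the following hold.
\begin{enumerate}[(i)]
\item $u(1)\le\inf_kv_k(1)$ on $(x_1+\Delta,x_2-\Delta)$ for some $\Delta\ge0$ with $\bE[\Delta^2\mid\cF_0]\le N$.
\item With conditional probability at least $1-N/T$, we have $u(T)\le\inf_kv_k(T)$ on $[x_1+N_0T,x_2-N_0T]$.
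\end{enumerate}
\end{lemma}

\begin{proof}
Let $j\in(x_1,x_2)$ be an integer at distance $R\ge10$ from the endpoints. By \eqref{eq:stability}, the inequality $u(1-)\le\inf_kv_k(1-)+\delta$ fails on $[j-3,j+3]$ with probability at most $Ne^{-cR}$. Sum over $j$ and use $D_a(v+\delta)\le D_{a'}v$. This gives (i). Part (ii) follows by iterating (i) and applying Chebyshev's inequality to the martingale part of the sum of the losses.
\end{proof}

Given $\cF_0$-measurable data $u_0$ and $v_0$, put $u(n)=\Phi_n^{5\delta}u_0$ and $v(n)=\Phi_n^{8\delta}v_0$. Define the \emph{edge} by
$$
\ell_n=\inf\{x:u(n,x)>v(n,x)\}.
$$
We always assume that $\ell_0>-\infty$. If $\ell_n=\infty$, then the edge stays infinite, and we set its later increments equal to zero. By Lemma \ref{lem:speed}(i), for every $C\ge1$,
\begin{equation}\label{eq:OmegaC}
\bP(\Omega_C)\ge1-N/C,\qquad\text{where }\ \Omega_C:=\Big\{\sum_{n<T}(\ell_n-\ell_{n+1})_+^2\le CT\Big\}.
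\end{equation}
On $\Omega_C$, the total leftward motion of the edge up to time $T$ is at most $\sqrt C\,T$.

A \emph{steering} is a sequence of $\cF_{n-1}$-measurable numbers $y_n\in[-\delta,\delta]$. The steered pair $(\tilde u,\tilde v)$ evolves like $(u,v)$, with the same noise, except that both components are translated to the right by $y_n$ after the dilation at time $n$. Let $Y_n$ be its edge, and put $X_n=y_1+\dots+y_n$. We use two facts. First, the transition kernel of the pair commutes with translations, so
\begin{equation}\label{eq:law}
(Y_n-X_n)_{n\ge0}\ \text{ has the same law as }\ (\ell_n)_{n\ge0}.
\end{equation}
Second, a translate of $D_au$ by at most $a'\le a$ lies between $D_{a-a'}u$ and $D_{a+a'}u$. By comparison, for $0\le s<t$,
\begin{equation}\label{eq:steered}
\Phi_t^{4\delta}u_0\le\tilde u(t)\le\Phi_t^{6\delta}u_0,\qquad\tilde v(t)\ge\Phi^{7\delta}_{s,t}\tilde v(s)\ge\Phi_{s,t}^{6\delta}\tilde v(s)+\delta .
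\end{equation}

The next lemma says that the points to which the edge can be steered fill a set of positive density. No law of large numbers for the edge is required.

\begin{lemma}\label{lem:steering}
Let $t\ge8$, and let $\cA$ be a Borel set of real sequences $(\ell_0,\dots,\ell_t)$ for all of which $t$ is $J$-regular. Let $\cD\subset\bR$ be a random measurable set. Suppose that for every steering, almost surely,
$$
(Y_n-X_n)_{n\le t}\in\cA\quad\Longrightarrow\quad[Y_t-1,Y_t+1]\subset\cD .
$$
Then $\bP((\ell_n)_{n\le t}\in\cA)\le N(J,\delta)\,\big(t^{-1}\bE|\cD|\big)^{1/2}$.
\end{lemma}

\begin{proof}
Choose $k_0$ with $2^{k_0+2}\le t<2^{k_0+3}$. We define one steering for each $\alpha\in\{0,1\}^{k_0}$. Write $\hat\ell_n=Y_n-X_n$ and
$$
s_k=t-2^k,\qquad r_k=\delta2^{k-2},\qquad P_k=2\hat\ell_{s_k}-\hat\ell_{s_{k+1}} .
$$
Thus $P_k$ is the linear prediction of $\hat\ell_t$ made at time $s_k$. For $k=k_0,\dots,1$, \emph{stage $k$} consists of the $2^{k-1}$ times $s_k+1,\dots,s_{k-1}$. We call it \emph{exceptional} if $|P_k-P_{k+1}|>r_k$. During stage $k$ we translate, in equal steps, by the total amount
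$$
d_k=\alpha_kr_k-(P_k-P_{k+1})1_{\{\text{stage $k$ is not exceptional}\}} .
$$
We do not translate at other times, or in a stage that begins after the edge has become infinite. This is a steering, because $|d_k|\le2r_k=\delta2^{k-1}$.

Put $x_k=P_k+\sum_{k\le l\le k_0}d_l$ and $I_k=[x_k,x_k+r_k)$ for $1\le k\le k_0+1$. Then
\begin{equation}\label{eq:xk}
x_k=x_{k+1}+\alpha_kr_k+(P_k-P_{k+1})1_{\{\text{stage $k$ is exceptional}\}} .
\end{equation}
So at a stage that is not exceptional, $I_k$ is the left or the right half of $I_{k+1}$, according to the value of $\alpha_k$.

In the notation of Theorem \ref{thm:known}(i), we have $\hat\ell_t-P_k=2^{k+1}(A_k(t)-A_{k+1}(t))$. Hence there is an integer $J_1=J_1(J,\delta)$ such that, on $\{\hat\ell\in\cA\}$,
\begin{equation}\label{eq:J1}
\sum_{k=1}^{k_0}r_k^{-2}|P_k-P_{k+1}|^2\le J_1\qquad\text{and}\qquad|Y_t-x_1|=|\hat\ell_t-P_1|\le4J .
\end{equation}
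Let $\mathcal M$ be the uncentered Hardy--Littlewood maximal operator, and set
$$
G_0=(4J+1)\mathcal M1_\cD,\qquad G_{m+1}=(J_1+2)\mathcal MG_m .
$$
Let $n_k$ be the number of exceptional stages among $k_0,\dots,k$. If the edge is finite at time $s_k$ and the part of the sum in \eqref{eq:J1} over these stages is at most $J_1$, then $n_k\le J_1$, and we put
$$
\Xi_k=\frac1{r_k}\int_{I_k}G_{J_1-n_k}\,dx .
$$
Otherwise we put $\Xi_k=0$.

Now freeze the noise, the data, and $\cD$, and let the digits $\alpha_k$ be independent and uniform. The predictions $P_k$ and $P_{k+1}$ depend only on the digits $\alpha_l$ with $l>k$. We claim that the average of $\Xi_k$ over $\alpha_k$ is at most $\Xi_{k+1}$. We may assume that $\Xi_k$ is given by the integral above. If stage $k$ is not exceptional, the claim holds with equality by \eqref{eq:xk}. If it is exceptional, then $I_k\cup I_{k+1}$ lies in an interval of length $(J_1+2)r_k$, and so
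$$
\Xi_k\le(J_1+2)\inf_{I_{k+1}}\mathcal MG_{J_1-n_k}=\inf_{I_{k+1}}G_{J_1-n_{k+1}}\le\Xi_{k+1}.
$$
This proves the claim. By \eqref{eq:J1} and the hypothesis on $\cD$, we have $\Xi_1\ge1$ on $\{\hat\ell\in\cA\}$. Since $\mathcal M$ is bounded on $L_2$,
$$
2^{-k_0}\sum_\alpha1_{\hat\ell\in\cA}\le\Xi_{k_0+1}\le r_{k_0+1}^{-1/2}\|G_{J_1}\|_{L_2}\le N(J,\delta)\big(|\cD|/t\big)^{1/2}.
$$
Take expectations and use \eqref{eq:law} for each $\alpha$.
\end{proof}

Our first application turns an approximate inequality at typical points into an exact inequality on a long interval.

\begin{lemma}\label{lem:sync}
Let $u_0$ and $v_0$ be $\cF_0$-measurable data, which may depend on $T$. Suppose that
\begin{equation}\label{eq:approx}
\lim_{T\to\infty}\ \sup_{T/2\le t\le T}\ \sup_x\ \bP\Big(\sup_{|y-x|\le1}\big(\Phi_t^{6\delta}u_0-\Phi_t^{6\delta}v_0\big)(y)\ge\delta\Big)=0 .
\end{equation}
Then, for every $R>0$, we have $\Phi_T^{4\delta}u_0\le\Phi_T^{8\delta}v_0$ on $[-RT,RT]$ with high probability.
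\end{lemma}

\begin{proof}
Let $u_0'$ equal $u_0\wedge v_0$ to the left of $-(R+N_0)T$ and $u_0$ elsewhere. By Lemma \ref{lem:speed}, $\Phi_T^{4\delta}u_0\le\Phi_T^{5\delta}u_0'$ on $[-RT,\infty)$ with high probability. It remains to show that the edge for the data $(u_0',v_0)$ satisfies $\bP(\ell_T\le RT)\to0$.

On $\Omega_C\cap\{\ell_T\le RT\}$, both $\max_n|\ell_n|$ and $\sum_n|\ell_{n+1}-\ell_n|$ are at most $C'T$, with $C'$ independent of $T$. By Theorem \ref{thm:known}(i), there is a $J$ such that at least $T/4$ of the times $t\in[T/2,T]$ are then $J$-regular. Let $\cA_t$ be the set of sequences for which $t$ is $J$-regular and $|\ell_t|\le C'T$. We obtain
$$
\bP(\ell_T\le RT)\le\frac NC+\frac4T\sum_{T/2\le t\le T}\bP(\ell\in\cA_t).
$$
For any steering, $\tilde u(t,Y_t)\ge\tilde v(t,Y_t)$ whenever $Y_t$ is finite. By \eqref{eq:steered}, this gives $\Phi_t^{6\delta}u_0\ge\Phi_t^{6\delta}v_0+\delta$ at $Y_t$. So Lemma \ref{lem:steering} applies with $\cD$ equal to the set of points $|x|\le(C'+2)T$ at which the event in \eqref{eq:approx} occurs. We have $\bE|\cD|=o(T)$ uniformly in $t$. Let $T\to\infty$ and then $C\to\infty$.
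\end{proof}

Our second application concerns fronts.

\begin{definition}\label{def:phase}
A \emph{phase} is an entire solution $z$ of \eqref{eq:main} which is a measurable function of $W$ and commutes with integer time shifts, space translations, and reflection. Put
\begin{equation}\label{eq:front}
v_0=z(0)1_{x<0}+u^-(0)1_{x\ge0}.
\end{equation}
For an integer $j\le0$, let $w^j$ start from $v_0$, solve \eqref{eq:main} between integer times, and be reset to $z$ on $(-\infty,j)$ at every integer time. The phase $z$ is \emph{resistant} if, for every $R$,
\begin{equation}\label{eq:resistant}
\bE\int_{j-R}^{j+R}|z(t,x)-w^j(t,x)|\,dx\to0\qquad\text{as }\min\{t,|j|\}\to\infty .
\end{equation}
\end{definition}

For any phase $z$, the process $\Phi_{s,t}^{6\delta}z(s)$ increases as $s\to-\infty$. Its limit $\bar z(t)\ge z(t)$ is an entire solution of the $6\delta$-dilated equation. It is again a function of $W$ with the same symmetries.

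\begin{lemma}\label{lem:front}
Let $z$ be a resistant phase, and let $v_0$ be given by \eqref{eq:front}. Then $\Phi_T^{13\delta}v_0\ge z(T)$ on $(-\infty,2\delta T)$ with high probability.
\end{lemma}

\begin{proof}
Take $u_0=z(0)$, so that $\ell_0\ge0$. It suffices to prove that
\begin{equation}\label{eq:edge}
\bP(\ell_T\le-3\delta T)\to0 .
\end{equation}
Indeed, translate the pair to the right by $5\delta$ at every step. As in \eqref{eq:steered}, we have $z(T)\le\tilde u(T)$ and $\tilde v(T)\le\Phi_T^{13\delta}v_0$. As in \eqref{eq:law}, the edge of this pair has the law of $\ell_T+5\delta T$.

Call $t$ a \emph{record} if $\ell_t+2\delta t$ is negative and smaller than $\ell_s+2\delta s$ for all $s<t$. On $\Omega_C\cap\{\ell_T\le-3\delta T\}$, the sum of $(\ell_{t-1}-\ell_t)_+$ over the records $t\le T$ is at least $\delta T$. By the Cauchy--Schwarz inequality there are at least $3c_0T$ records, where $c_0=\delta^2/(3C)$. On the same event, $\max_n|\ell_n|\le\sqrt C\,T$ and $\sum_n|\ell_{n+1}-\ell_n|\le2\sqrt C\,T$. Let $\cA_t$ be the set of sequences for which $t$ is a $J$-regular record and $|\ell_t|\le\sqrt C\,T$. For large $J$, Theorem \ref{thm:known}(i) gives
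\begin{equation}\label{eq:records}
\bP(\ell_T\le-3\delta T)\le\frac NC+\frac1{c_0T}\sum_{c_0T\le t\le T}\bP(\ell\in\cA_t).
\end{equation}

Take any steering, and suppose that $Y-X\in\cA_t$. Since $|y_n|\le\delta$ and $t$ is a record, we have $Y_t\le-\delta t$ and $Y_s\ge Y_t$ for all $s\le t$. Put $j=\lfloor Y_t\rfloor$. Then $\tilde v(s)\ge\tilde u(s)\ge z(s)$ on $(-\infty,j)$ for all $s\le t$. By comparison and induction on $s$, it follows that $\tilde v(s)\ge w^j(s)$ for $s\le t$. Now \eqref{eq:steered} shows that, for $1\le m\le t$,
\begin{equation}\label{eq:rare}
\sup_{[j,j+1]}\big(\bar z(t)-\Phi^{6\delta}_{t-m,t}w^j(t-m)\big)\ge\delta .
\end{equation}
Thus Lemma \ref{lem:steering} applies with $\cD$ equal to the union of the intervals $[j-1,j+2]$ over the integers $j\in[-(\sqrt C+2)T,-\delta t]$ that satisfy \eqref{eq:rare}.

We estimate the probability of \eqref{eq:rare} for nonrandom $j$ and $t$ in these ranges. By stationarity, $\bar z(t)-\Phi_{t-m,t}^{6\delta}z(t-m)$ tends to zero on $[j,j+1]$ in probability as $m\to\infty$, uniformly in $j$ and $t$. For fixed $m$, the same holds for $\Phi_{t-m,t}^{6\delta}z(t-m)-\Phi_{t-m,t}^{6\delta}w^j(t-m)$ as $T\to\infty$, by \eqref{eq:resistant} and \eqref{eq:stability}. Hence $\bE|\cD|/T\to0$ uniformly in $t$, as $T\to\infty$ and then $m\to\infty$. Letting $C\to\infty$ in \eqref{eq:records} proves \eqref{eq:edge}.
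\end{proof}

\subsection{Growth of droplets}\label{sub:droplet}

We now show that a resistant phase takes over from the minimal solution as soon as the field is increased.

\begin{proposition}\label{prop:droplet}
If $z$ is a resistant phase, then $\bE\varphi(z(0,0))\le m^-(h+\ep)$ for every $\ep>0$.
\end{proposition}

\begin{proof}
Put $U=u^{-,16\delta}$. By Proposition \ref{prop:removal}, it is enough to show that $\bE\varphi(z(0,0))\le\bE\varphi(U(0,0))$ for each $\delta$. We know nothing about the rate of mixing of $z$, so we give each block its own copy of $z$.

\smallskip
\emph{(Step 1). (Blocks).} Let $M=\lceil(2N_0+1)/\delta\rceil$. For a large integer $n$, put $T=(M+2)n$ and $L=3N_0T$. For $(k,j)\in\bZ^2$, let $W^{k,j}$ equal $W$ on $((k-1)T,(k+1)T]\times[jn-10L,jn+10L]$. Elsewhere let it equal an auxiliary white noise, chosen independently for each site. Let $z^{k,j}$ be the phase $z$ computed from $W^{k,j}$. We say that the site $(k,j)$ is
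\begin{itemize}
\item \emph{occupied} if $U(kT)\ge z^{k,j}(kT)$ on $[jn-L,jn+L]$;
\item \emph{seeded} if $U((k-1)T)\ge T$ on $[jn-5L,jn+5L]$.
\end{itemize}
Let $E_{k,j}$ be the event that both of the following implications hold. If $(k,j)$ is seeded, then it is occupied. If $(k,j)$ is occupied, then so are $(k+1,j\pm1)$.

Let $\cG_{k,j}$ be generated by $W$ on $((k-1)T,(k+1)T]\times[jn-11L,jn+11L]$ and by the auxiliary noises of $(k,j)$ and $(k+1,j\pm1)$. Call $(k,j)$ \emph{good} if the $\cG_{k,j}$-core of $E_{k,j}$ occurs. The good sites have a range of dependence that does not depend on $n$.

\smallskip
\emph{(Step 2). (Sites are good with high probability).} We treat $(0,0)$. In this step $z$, $\bar z$, $u^-$, and the flows $\Phi^a$ are computed from $W^{0,0}$, and all assertions hold with high probability. Let $v(0)$ equal $z(0)$ on $[-L,L]$ and $-T$ elsewhere, and put $v(t)=\Phi_t^{15\delta}v(0)$.

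At time $n$, Lemma \ref{lem:speed} gives $v(n)\ge z(n)$ on $[-L_1,L_1]$, where $L_1=L-N_0n$. Moreover, the pair $(u^-(0),v(0))$ satisfies \eqref{eq:approx}, because $\Phi_t^{6\delta}u^-(0)\le u^{-,6\delta}(t)$ and $\Phi_t^{6\delta}v(0)\ge\Phi_t^{6\delta}(-\infty)$. So Lemma \ref{lem:sync} gives $v(n)\ge u^-(n)$ on $[-5L,5L]$.

Thus $v(n)$ dominates the front $z(n)1_{x<L_1}+u^-(n)1_{x\ge L_1}$ on $(-L_1,5L)$. We apply Lemmas \ref{lem:front} and \ref{lem:speed} during the next $Mn$ steps, and then do the same for the reflected front. This gives
$$
v(T-n)\ge z(T-n)\quad\text{on }[-L_2,L_2],\qquad L_2=L_1+\delta Mn\ge L+(N_0+1)n .
$$
By Lemma \ref{lem:speed} again,
\begin{equation}\label{eq:v1}
v(T)\ge\Phi_{T-n,T}^{8\delta}z(T-n)\quad\text{on }[-L-n,L+n].
\end{equation}

Let $z'$ be one of $z^{1,\pm1}$. Let $W'$ agree with the noise of $z'$ at negative times and with $W^{0,0}$ at positive times, and let $\bar z'$ be $\bar z$ computed from $W'$. Thus $W'$ is $W^{0,0}$ with its past resampled. The restriction of $\bar z(0)$ to $[-1,1]$ is a limit in probability of functions of the noise on $[-t,0]\times\bR$, as $t\to\infty$. By stationarity, the supremum of $|\bar z'(t)-\bar z(t)|$ over $[x-1,x+1]$ therefore tends to zero in probability, uniformly in $x$. Together with the definition of $\bar z$, this shows that the pair $(\bar z'(T-n),z(T-n))$ satisfies \eqref{eq:approx} on the time interval $[T-n,T]$. Since $\bar z'(0)\ge z'(0)$, Lemmas \ref{lem:sync} and \ref{lem:speed} give
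\begin{equation}\label{eq:v2}
\Phi_{T-n,T}^{8\delta}z(T-n)\ge\Phi_{T-n,T}^{4\delta}\bar z'(T-n)\ge\Phi_T^\delta z'(0)\ge z'(T)\quad\text{on }[-2L,2L].
\end{equation}

Now let $U_1,U_2,\dots$ be the resampled copies of $U$ from Remark \ref{rmk:local}. By Lemma \ref{lem:cell}(i) and a union bound, we have $\inf_mU_m(0)\ge-T$ and $z(-T)\le T$ on $[-5L,5L]$. Apply Lemma \ref{lem:speed} to the copies restarted from $U_m(0)\vee v(0)$. It shows that every copy for which $(0,0)$ is occupied satisfies $U_m(T)\ge v(T)$ on $[-2L,2L]$. By \eqref{eq:v1} and \eqref{eq:v2}, the sites $(1,\pm1)$ are then occupied for that copy. In the same way, Lemma \ref{lem:speed} on $[-T,0]$ shows that $(0,0)$ is occupied for every copy for which it is seeded. Hence $(0,0)$ is good with high probability.

\smallskip
\emph{(Step 3). (Seeds).} Let $S_{k,j}$ be the core of the event that $(k,j)$ is seeded, taken with respect to $W$ on $((k-1)T-2,(k-1)T]\times\bR$. Add to $W$ a large constant on a long bounded part of this strip. By Lemma \ref{lem:cell}(ii), the event $S_{k,j}$ then has positive probability. By the Cameron--Martin theorem, it has positive probability without the shift as well. This probability does not depend on $(k,j)$.

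By Step 2 and Theorem \ref{thm:known}(ii), with high probability there is, for every $k\le0$, a path of good sites from level $k$ to $(0,0)$. Let $(k,j_k)$ be the leftmost starting point of such a path. Its existence and position are determined by the auxiliary noises and by $W$ after time $(k-1)T$. These are independent of the events $S_{k,j}$, $j\in\bZ$. We apply the conditional Borel--Cantelli lemma as $k\to-\infty$. It shows that, almost surely on the event that all these paths exist, some $S_{k,j_k}$ occurs. Then $(k,j_k)$ is occupied, and hence so is $(0,0)$.

We conclude that $U(0,0)\ge z^{0,0}(0,0)$ with high probability. Since $z^{0,0}$ has the law of $z$, letting $n\to\infty$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:end}

It remains to find resistant phases. For $y\in\bR$ and $s\in\bZ$, let $V_s^y$ start at time $s$ from $u^+(s)1_{x<y}+u^-(s)1_{x\ge y}$. Let it solve \eqref{eq:main} between integer times and be reset to $u^-$ on $[y,\infty)$ at every integer time. Then $u^-\le V_s^y\le u^+$. By comparison, $V_s^y$ decreases to a limit $V^y$ as $s\to-\infty$, and $V^y$ increases to an entire solution $z$ as $y\to\infty$.

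\begin{lemma}\label{lem:z}
The process $z$ is a resistant phase.
\end{lemma}

\begin{proof}
By construction, $z$ commutes with space translations and integer time shifts. In the notation of Definition \ref{def:phase}, comparison gives $V^0\le w^j\le z$. The function $(z-V^0)(t,j+\cdot)$ has the law of $(z-V^{-j})(0,\cdot)$, and \eqref{eq:resistant} follows.

It remains to prove the reflection symmetry. For this we count sign changes, as in \cite{KPP}. Let $V=V_s^y$ with $y>0$. Let $V'$ be the mirror construction with the same noise, which is reset to $u^-$ on $(-\infty,-y]$. We claim that $w=V-V'$ satisfies
\begin{equation}\label{eq:sign}
w_-(t,x)\,w_+(t,x')=0\qquad\text{for all }x<x'\text{ and }t\ge s .
\end{equation}
This holds at time $s$. A reset makes $w\ge0$ on $(-\infty,-y]$ and $w\le0$ on $[y,\infty)$, and changes nothing else. So it preserves \eqref{eq:sign}. Between resets, Lemma \ref{lem:kato} and \eqref{eq:onesided} give, with $P=1+|V|+|V'|$,
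$$
dw_\pm\le\big(\partial_x^2w_\pm+(N-cP^\beta)w_\pm\big)dt+\varsigma_\pm dF,\qquad|\varsigma_\pm|\le NP^\gamma w_\pm .
$$
Apply It\^o's product rule to $(w_-,\psi_1)(w_+,\psi_2)$, where $\psi_1,\psi_2\ge0$ have disjoint supports. All moments are finite, because $u^-\le V,V'\le u^+$. For white noise the cross variation vanishes. For colored noise its density is at most $NP(x)^\gamma P(x')^\gamma w_-(x)w_+(x')$, and the dissipative terms absorb it because $2\gamma<\beta$. Hence $q(t,x,x')=\bE[w_-(t,x)w_+(t,x')]$ satisfies
$$
q_t\le q_{xx}+q_{x'x'}+Nq\qquad\text{on }\{x<x'\}
$$
in the sense of distributions. The function $q$ is bounded and vanishes on the diagonal and at the preceding integer time. So $q=0$ by the maximum principle, and \eqref{eq:sign} follows.

Let $s\to-\infty$ and $y\to\infty$. Then \eqref{eq:sign} holds for $z-z'$, where $z'$ is the limit of the mirror construction. The function $(z-z')(t,\cdot)$ is stationary. By recurrence, each sign that it takes is taken arbitrarily far to the left and to the right. So it does not change sign. Since $W$ is ergodic under space translations, either $z(t)\ge z'(t)$ almost surely or $z(t)\le z'(t)$ almost surely. The two have the same mean by symmetry, and therefore $z=z'$.
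\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
\emph{(Step 1). (The maximal solution is resistant).} The functions $m^\pm$ are nondecreasing. By Lemma \ref{lem:z} and Proposition \ref{prop:droplet}, $\bE\varphi(z(0,0))\le m^-(h+\ep)$ for all $\ep>0$. Suppose that $m^-$ is continuous at $h$. Since $u^-\le V^y\le z$ and $\varphi$ is strictly increasing, we get $V^y=u^-$ for all $y$.

Our assumptions are invariant under the change $(u,x)\mapsto(-u,-x)$, which exchanges the two extremal solutions. So we also have the following statement. Let $\hat V^y$ start at time $0$ from $u^+(0)1_{x<y}+u^-(0)1_{x\ge y}$ and be reset to $u^+$ on $(-\infty,y)$ at integer times. If $m^+$ is continuous at $h$, then for every $R$
$$
\bE\int_{y-R}^{y+R}(u^+-\hat V^y)(t,x)\,dx\to0\qquad\text{as }t\to\infty\text{ along the integers}.
$$
The left-hand side does not depend on $y$. For the phase $u^+$, the processes in Definition \ref{def:phase} satisfy $\hat V^j\le w^j\le u^+$. Hence $u_h^+$ is resistant whenever $m^+$ is continuous at $h$.

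\smallskip
\emph{(Step 2). (Ordering).} Let $h<h'$, and choose a continuity point $k\in(h,h')$ of $m^+$. Step 1 and Proposition \ref{prop:droplet} give
$$
m^+(h)\le m^+(k)\le m^-(h').
$$
So the intervals $(m^-(h),m^+(h))$, $h\in\bR$, are pairwise disjoint. Such an interval is nonempty exactly when $h\in E$, and (ii) follows. Now choose $k\in(h,h')\setminus E$. By comparison, $u_h^+\le u_k^+=u_k^-\le u_{h'}^-$, which is (i).

\smallskip
\emph{(Step 3). (Convergence).} Let $h\notin E$. By \eqref{eq:sandwich},
$$
|u(t)-u_h^+(t)|\le\Phi_{0,t}(+\infty)-\Phi_{0,t}(-\infty).
$$
The right-hand side is stationary in $x$ and has the law of $\Phi_{-t,0}(+\infty)-\Phi_{-t,0}(-\infty)$. This difference decreases to $u_h^+(0)-u_h^-(0)=0$ locally uniformly. Together with the moment bounds of Lemma \ref{lem:universal}, this gives \eqref{eq:conv}. Finally, let $u_0$ be independent of $W$ and distributed according to an invariant measure. Then \eqref{eq:conv} shows that this measure is the law of $u_h^+(0)$. The proof is complete.
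\end{proof}

\end{document}
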